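\documentclass[11pt,leqno]{article}
\usepackage{amssymb,latexsym,amsmath,theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
{\theorembodyfont{\rmfamily} \newtheorem{definition}{Definition}}
{\theorembodyfont{\rmfamily} \newtheorem{remark}{Remark}}
\newcommand{\abs}[1]{|#1|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\scal}{\operatorname{scal}}
\newenvironment{pf}[1][Proof]
{\par\medskip\noindent{\it #1}\quad}{\quad$\Box$\par\medskip}
\title{Mean Convex Spheres and Flat Handlebodies \\
as Solutions to the Half-Density Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{\begin{center}Introduction\end{center}}
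A conformal immersion $f:M\to\R^3$ with mean curvature $H$ has a
\emph{mean curvature half-density} $H\abs{df}$, which is invariant under
similarities. Kamberov, Pedit and Pinkall (\cite{kpp,kamberov}) proposed
to describe surfaces by this single quantity. That raises the following
question.
\\

{\bf Half-Density Problem:}
\textit{Given a half-density on a compact Riemann surface, is some constant
multiple of it the mean curvature half-density of a conformal immersion?
To what extent is the immersion unique?}
\\
\\
They reduced it to an eigenvalue problem for a Dirac operator. Three
difficulties remain after this reduction. Zeros of the eigenspinor give
branch points, the surface may have periods, and a multiple eigenvalue
gives solutions which are not similar to each other.

We treat positive half-densities. Such a half-density, together with the
conformal structure, amounts to a Riemannian metric $h$. If $g$ denotes the
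induced metric, the equation to be solved is
\begin{equation}\label{main}
H^2g=\lambda^2h,\qquad H>0,\qquad \lambda>0\ \mbox{constant}.
\end{equation}
Here $H$ is the average of the principal curvatures, and all data are smooth.
We call an immersion of $S^2$ an \emph{Alexandrov embedding} if it extends to
an immersion of the closed ball. Normals point outward, and the unit sphere
has $H=1$.

\begin{theorem}\label{sphere}
Let $h$ be any metric on $S^2$, and $\lambda_1$ the smallest positive
eigenvalue of its Dirac operator.\\
\hspace*{3mm} 1. The eigenvalue $\lambda_1$ is simple over the quaternions
(of complex multiplicity two), and its eigenspinors vanish nowhere.\\
\hspace*{3mm} 2. Up to similarity, exactly one Alexandrov embedding
$S^2\to\R^3$ solves (\ref{main}). For this solution $\lambda=\lambda_1$.
\end{theorem}

To our knowledge, simplicity and absence of zeros were known only under
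further assumptions. The Pl\"ucker formula of Ferus, Leschke, Pedit and
Pinkall \cite{flpp} gives simplicity when $\lambda_1^2\,{\rm Area}<16\pi$.
Zeros are excluded by a similar smallness condition (\cite{baer98,xu}), or
for generic metrics (\cite{hermann}). The quantity $\lambda_1^2\,{\rm Area}$
is unbounded among metrics on $S^2$. The related existence theorems of Ammann
\cite{ammann} and Anderson \cite{anderson}, where $H$ itself is prescribed,
allow branch points.

In arbitrary genus the ball is replaced by a flat handlebody. Let $V$ be a
compact oriented 3-dimensional handlebody and $M=\partial V$. We call a
conformal class on $M$ \emph{admissible} if it is induced by some metric on
$V$ with $\scal\ge0$ and $H>0$. This is obviously necessary for a flat
solution to exist. Our main theorem says that it is sufficient.

\begin{theorem}\label{handle}
Let $h$ be a metric on $M=\partial V$. There is a flat metric on $V$ whose
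boundary solves (\ref{main}) if and only if the conformal class of $h$ is
admissible. The flat metric is unique up to scaling and diffeomorphisms
fixing $M$ pointwise. The constant $\lambda$ equals
$$\Lambda(h):=\min_{\rho}\ \min\{\abs{\mu}:\mu\in{\rm spec}\,D_{h,\rho}\},$$
where $D_{h,\rho}$ is the Dirac operator of $h$, for a spin structure induced
from $V$, twisted by a representation $\rho:\pi_1(V)\to Sp(1)$.
In genus $0$ and $1$ every conformal class is admissible.
\end{theorem}

For boundaries of manifolds with $\scal\ge0$ and $H>0$, Hijazi, Montiel and
Zhang \cite{hmz} found a lower bound for the Dirac spectrum. It was refined
by Raulot \cite{raulot} and by Hijazi and Montiel \cite{hm}, and in our
notation it says $\Lambda(H^2g)\ge1$. We obtain the converse.

\begin{theorem}\label{fill}
A metric $h$ on $M$ equals $H^2g$ for some metric on $V$ with $\scal\ge0$
and $H>0$ if and only if its conformal class is admissible and
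$\Lambda(h)\ge1$. For the ball, the only condition is $\lambda_1(h)\ge1$.
\end{theorem}

A related setting is Ma's treatment of Blaschke's problem \cite{ma}. He
studies a surface together with a second conformal map, through invariants
of the pair. His \emph{co-touching} invariant turns out to be the Dirac
operator above. We proceed by choosing suitable partners for the surface.
A rotation varying across an annulus removes the periods along meridians. A
holomorphic coordinate rules out branch points. A nearby surface inherits the
flat filling. The analytic tools are Reilly's formula \cite{reilly} and the
spinorial argument of \cite{hmz,raulot,hm}. That argument shows that a
bounding surface comes from a first eigenspinor. The new point is that a first
eigenspinor gives a bounding surface.

Section 1 sets up the equations for one surface and for a pair.
Theorem~\ref{handle} is proved in section 2 by a continuity argument, and the
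other two theorems in section 3. Two facts about the distance to a mean convex
boundary are proved in the appendix.

\section{Surface theory in terms of spinors}

\subsection{Dirac operator and fundamental equations}

Let $V$ have genus $\gamma$, so that $\Gamma=\pi_1(V)$ is free of rank
$\gamma$. Choose disjoint meridians $m_1,\dots,m_\gamma\subset M$ bounding
discs which cut $V$ into a ball. Let $\tV$ be the universal cover and
$\tM=\partial\tV$. Since $\Gamma$ is the quotient of $\pi_1(M)$ by the normal
closure of the $m_j$, the surface $\tM$ is connected, and its first homology is
generated by the lifts of the $m_j$. A map from $\tM$ or $\tV$ to a Euclidean
space is \emph{equivariant} if $\Gamma$ acts on it through a homomorphism to
the group of rigid motions.

\begin{definition}
An equivariant immersion $f:\tM\to\R^3$ with unit normal $N$ \emph{bounds}
if it extends to an equivariant immersion of $\tV$ for which $N$ points
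outward. The extension induces a flat metric on $V$.
\end{definition}

Fix a spin structure on $V$ and restrict it to $M$. For a metric $h$ on $M$,
the spinor bundle $S$ is a right quaternionic line bundle. It has a Hermitian
product satisfying $(\psi p,\varphi q)=\bar p\,(\psi,\varphi)\,q$, whose real
part is denoted by $\langle\ ,\ \rangle$. An oriented orthonormal frame
$e_1,e_2$ and the parallel element $\nu=e_1e_2$ act on $S$ from the left like
$i,j,k$. The Dirac operator is
$$D=\nu\,(e_1\nabla_1+e_2\nabla_2)=e_2\nabla_1-e_1\nabla_2 .$$
It is the usual one for the Clifford multiplication $X\mapsto\nu X$.

For $\rho:\Gamma\to Sp(1)$, the spinors on $\tM$ with
$a^*\psi=\psi\rho(a)^{-1}$ for all $a\in\Gamma$ are the sections of a real
rank 4 bundle over $M$. On them $D$ defines a self-adjoint elliptic operator
$D_{h,\rho}$. It anticommutes with $\nu$, so its spectrum is symmetric. To a
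spinor we associate the 1-form
$$\omega(X)=(\psi,X\psi)\in\im\HH=\R^3 .$$
The next statement is the well-known spinor representation
(\cite{kpp,friedrich}).

\begin{proposition}\label{weier}
Let $D_{h,\rho}\psi=\lambda\psi$ with $\lambda>0$ and $\psi\not\equiv0$. Then
$\omega$ is closed and the zeros of $\psi$ are isolated. If $\omega=df$ on
$\tM$, then $f$ is equivariant, and where $\psi\ne0$ it is an immersion with
\begin{equation}\label{data}
g=\abs{\psi}^4h,\qquad N=\frac{(\psi,\nu\psi)}{\abs{\psi}^2},\qquad
H=\frac{\lambda}{\abs{\psi}^2}.
\end{equation}
In particular $f$ solves (\ref{main}) there.
\end{proposition}

\begin{pf}
We have $(\nabla_Y\omega)(X)=2\im(\psi,X\nabla_Y\psi)$. Hence
$$d\omega(e_1,e_2)=2\im(\psi,D\psi)=0,\qquad
{\rm div}_h\,\omega=-2\im(\psi,\nu D\psi)=-2\lambda(\psi,\nu\psi).$$
The map $X\mapsto(\psi,X\psi)$ from $TM\oplus\R\nu$ to $\im\HH$ is
$\abs{\psi}^2$ times an isometry. This gives $g$ and $N$, and then $H$ follows
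from $\Delta_gf=-2HN$. Equivariance follows from
$a^*\omega=\rho(a)\,\omega\,\rho(a)^{-1}$. A non-trivial solution of a Dirac
equation on a connected surface has a discrete zero set by \cite{baer97}.
\end{pf}

If $h_n\to h$ smoothly and $\rho_n\to\rho$, the bundles can be identified so
that the coefficients of $D_{h_n,\rho_n}$ converge smoothly (for the metric
see \cite{bg}). Thus the eigenvalues converge, and $L^2$-normalized
eigenspinors with bounded eigenvalues have smoothly convergent subsequences.
Since ${\rm Hom}(\Gamma,Sp(1))=Sp(1)^\gamma$ is compact, the minimum
$\Lambda(h)$ is attained and is continuous in $h$.

For $g=e^{2s}h$, conformal covariance reads
\begin{equation}\label{conf}
D_g(e^{-s/2}\psi)=e^{-3s/2}D_h\psi ,
\end{equation}
and $e^{-s/2}\psi$ defines with respect to $g$ the same form $\omega$ as
$\psi$ does with respect to $h$. In particular $\Lambda(c^2h)=\Lambda(h)/c$
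for constant $c>0$, and the condition $\Lambda(h)>0$ depends only on the
conformal class.

\subsection{A surface and its partners}\label{pair}

Let $D\psi=\lambda\psi$, and let $q$ be a map into $\HH=\R^4$. The Leibniz
rule gives
\begin{equation}\label{pairs}
\big(\psi,(D-\lambda)(\psi q)\big)\,dA_h=-\,\omega\wedge dq .
\end{equation}

\begin{remark}
Suppose $\omega=df$ with $f$ immersed, and write
$a_{ij}=\langle f_i,q_j\rangle$, where subscripts are derivatives along
$e_1,e_2$. After translation to a common point, $q$ \emph{co-touches} $f$ in
the sense of \cite{ma} when
$$\theta'=(a_{11}+a_{22})+{\rm i}(a_{12}-a_{21})$$
vanishes. Put $e=q_2+Nq_1$. From $f_2=Nf_1$ we get
$$(df\wedge dq)(e_1,e_2)=f_1e,\qquad
\theta'=\langle f_2,e\rangle+{\rm i}\langle f_1,e\rangle .$$
So $\psi q$ is again a $\lambda$-eigenspinor exactly when $qb$ co-touches $f$
for every constant $b\in\HH$. The second surface is then given by
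$d\hat f=\bar q\,df\,q$. The equality case of Proposition~\ref{bound} below
says that such a $q$, arising from a global eigenspinor, is constant when $f$
bounds.
\end{remark}

Now let $G$ be a metric on $V$, with boundary metric $g$, outward normal $\nu$
and second fundamental form $A$, so that ${\rm tr}\,A=2H$. Its spinor bundle
restricts to $S$, and along $M$
\begin{equation}\label{gauss}
\nabla^G_X=\nabla_X-\tfrac12(AX)\nu,\qquad
\nu\,(e_1\nabla^G_1+e_2\nabla^G_2)=D_g-H .
\end{equation}
The next result is due to \cite{hmz,raulot,hm} in the untwisted case. We
repeat the proof because we need the twisted one.

\begin{proposition}\label{bound}
If $G$ has $\scal\ge0$ and $H>0$, then $\Lambda(H^2g)\ge1$. If moreover $G$ is
flat, then $\Lambda(H^2g)=1$. In that case every eigenspinor of eigenvalue
$1$, for any $\rho$, vanishes nowhere, and its form is $\omega=du|_{\tM}$ for
an orientation preserving developing map $u:\tV\to\R^3$ of a constant
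multiple of $G$.
\end{proposition}

\begin{pf}
By (\ref{conf}), a $\lambda$-eigenspinor for $H^2g$ corresponds to a solution
of $D_g\varphi=\lambda H\varphi$. The twisted spinor bundle extends over $V$.
Complexify it, and let $\mathcal D$ be its Dirac operator. Along $M$ write
$\Phi_\pm=\frac12(1\pm{\rm i}\nu)\Phi$.

If $\mathcal D\Phi=0$, then $\nabla^G_\nu\Phi=(D_g-H)\Ph by (\ref{gauss}).
The Lichnerowicz formula therefore gives
\begin{equation}\label{lich}
\int_V\Big(\abs{\nabla^G\Phi}^2+\frac{\scal}{4}\abs{\Phi}^2\Big)
=\int_M\re\langle(D_g-H)\Phi,\Phi\rangle .
\end{equation}
The boundary conditions $\Phi_+=0$ and $\Phi_-=0$ are elliptic and adjoint to
each other (\cite{bb,hm}). Neither admits a non-zero solution of
$\mathcal D\Phi=0$. Indeed, Green's formula gives
$\int_M\abs{\Phi_+}^2=\int_M\abs{\Phi_-}^2$, so such a solution vanishes on
$M$, and it is parallel by (\ref{lich}). Consequently there is a smooth $\Ph
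with $\mathcal D\Phi=0$ and $\Phi_+=\varphi_+$.

We have $D_g\varphi_+=\lambda H\varphi_-$, and
$\abs{\varphi_\pm}^2=\frac12\abs{\varphi}^2$ because $\varphi$ is real. The
right side of (\ref{lich}) thus equals
\begin{align*}
&\int_MH\big(2\lambda\re\langle\varphi_-,\Phi_-\rangle
-\abs{\varphi_+}^2-\abs{\Phi_-}^2\big)\\
&\qquad=\frac{\lambda^2-1}{2}\int_MH\abs{\varphi}^2
-\int_MH\abs{\Phi_--\lambda\varphi_-}^2 .
\end{align*}
Hence $\abs{\lambda}\ge1$. If $\lambda=1$, then $\Ph is parallel and equal to
$\varphi$ on $M$, so it is real. The form $X\mapsto(\Phi,X\Phi)$ on $\tV$ is
then parallel, and its primitive $u$ is a developing map of $\abs{\Phi}^4G$.

Conversely, if $G$ is flat, the parallel spinors on $\tV$ form a quaternionic
line. A non-zero one transforms by some $\rho$, and by (\ref{gauss}) its
restriction solves $D_g\varphi=H\varphi$.
\end{pf}

We also need partners which are not spinors. Let $G$ be flat with $H>0$, and
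let $\hat f:\tM\to\R^k$ be any equivariant map. It has an equivariant harmonic
extension $\hat u$ to $\tV$. To get it, take any smooth equivariant extension
and correct it by solving a Dirichlet problem in the associated flat Euclidean
vector bundle. Reilly's formula \cite{reilly}, summed over the components of
$\hat u$, says
$$-\int_V\abs{\nabla^2\hat u}^2=\int_M\Big(2H\abs{\partial_\nu\hat u}^2
+2\langle\partial_\nu\hat u,\Delta_g\hat f\rangle
+\langle A,d\hat f\cdot d\hat f\rangle\Big).$$
It applies here because it comes from a pointwise divergence identity whose
terms are all $\Gamma$-invariant. Completing the square, we get
\begin{equation}\label{reilly}
\int_V\abs{\nabla^2\hat u}^2
+\int_M2H\Big|\partial_\nu\hat u+\frac{\Delta_g\hat f}{2H}\Big|^2
=\int_M\Big(\frac{\abs{\Delta_g\hat f}^2}{2H}
-\langle A,d\hat f\cdot d\hat f\rangle\Big).
\end{equation}
Miao and Wang \cite{mw} used this identity for isometric $\hat f$. Wherever
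$\hat f$ is conformal, the trace-free part of $A$ drops out and
$\langle A,d\hat f\cdot d\hat f\rangle=H\abs{d\hat f}^2$.

\section{Existence and uniqueness of solutions}

\subsection{Preparation}

We call $h$ \emph{solvable} if some flat metric on $V$ solves (\ref{main}). By
Proposition~\ref{bound}, necessarily $\lambda=\Lambda(h)>0$.

\begin{definition}
Let $\Lambda(h)>0$. A \emph{ground state} of $h$ is an $L^2$-normalized
solution of $D_{h,\rho}\psi=\Lambda(h)\psi$ for some $\rho$.
\end{definition}

If $h$ is solvable, Proposition~\ref{bound} shows that each ground state has no
zeros and generates an immersion which bounds. Conversely, if one ground state
has these properties, then $h$ is solvable by Proposition~\ref{weier}. The
periods along the meridians never cause trouble:

\begin{lemma}\label{period}
The form $\omega$ of a ground state is exact on $\tM$.
\end{lemma}

\begin{pf}
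Let $m$ be one of the $m_j$. Take an annulus $m\times[0,1]\subset M$ disjoint
from the other meridians, and identify it with one of its lifts. Let $\beta$ be
a function of the second variable, equal to $0$ near $0$ and to $1$ near $1$.
For $b\in\im\HH$ put $q_t=\exp(t\beta b)$. Define $\psi_t=\psi q_t$ on the
annulus and $\psi_t=\psi$ elsewhere.

Reglue the flat bundle along $m\times\{1\}$ by the constant $\exp(tb)$, so that
$\psi_t$ becomes a smooth twisted spinor. The new flat bundle still has trivial
holonomy along every $m_j$. It therefore comes from a representation of
$\Gamma$. With $\lambda=\Lambda(h)$, it follows that
$\|D\psi_t\|^2\ge\lambda^2\|\psi_t\|^2=\lambda^2$. On the other hand,
(\ref{pairs}) gives
$$\|D\psi_t\|^2=\lambda^2-2\lambda t\int\re(\omega\wedge d\beta\;b)+O(t^2).$$
So the integral vanishes. Up to sign it is $\langle\oint_m\omega,b\rangle$, and
$b$ is arbitrary. Hence $\omega$ has no period along any lift of any $m_j$.
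\end{pf}

\subsection{Exclusion of branch points}

\begin{lemma}\label{zeros}
Let $h_n$ be solvable metrics converging smoothly to $h$, with
$\Lambda(h)>0$. If ground states $\psi_n$ of $h_n$ converge smoothly to $\psi$,
then $\psi$ has no zeros.
\end{lemma}

\begin{pf}
Suppose $\psi(p)=0$. Choose closed concentric discs $B\subset B'$ about $p$ in
an $h$-holomorphic coordinate $w$ with $w(p)=0$, such that $p$ is the only zero
in $B'$. There are $h_n$-holomorphic functions $w_n$ on $B'$ converging
smoothly to $w$. For instance, solve the Dirichlet problem for $h_n$ with
boundary values $\re w$, and add ${\rm i}$ times the conjugate function
vanishing at $p$.

Let $\chi$ be a cut-off function equal to $1$ on $B$ and supported in the
interior of $B'$. Apply (\ref{reilly}) to the flat metric determined by
$\psi_n$ and to the partner $\hat f=\chi w_n:M\to\R^2$. The left side is
non-negative.

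On $B'\setminus B$ the spinors $\psi_n$ stay away from zero for large $n$.
Hence $g_n$, $A_n$ and $1/H_n$ converge there, and this annulus contributes a
bounded amount to the right side. On $B$ the partner is harmonic and conformal.
Using (\ref{data}) and the conformal invariance of $\abs{dw_n}^2dA$, we conclude
that
$$\int_B\frac{\Lambda(h_n)}{\abs{\psi_n}^2}\,\abs{dw_n}^2\,dA
=\int_BH_n\abs{dw_n}^2\,dA\le C$$
with $C$ independent of $n$. By Fatou's lemma $\abs{\psi}^{-2}$ is integrable
on $B$. This is impossible, since $\abs{\psi}\le C'\abs{w}$.
\end{pf}

\subsection{Transfer of the filling}

\begin{lemma}\label{transfer}
Let $f$, $f_n$ and $\hat f_n$ be equivariant immersions $\tM\to\R^3$, whose
holonomies may differ. Suppose that $f$ has $H>0$, and that both $f_n$ and
$\hat f_n$ converge to $f$ smoothly on compact sets, together with their
normals. If every $f_n$ bounds, then $\hat f_n$ bounds for all large $n$.
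\end{lemma}

\begin{pf}
Let $G_n$ be a flat metric on $V$ given by an extension of $f_n$. Let
$\hat u_n$ be the equivariant $G_n$-harmonic extension of $\hat f_n$. We show
that it is an immersion.

Since $\Delta_gf=-2HN$ and $\langle A,g\rangle=2H$, the right side of
(\ref{reilly}) for $G_n$ and $\hat f_n$ tends to zero. Therefore
\begin{equation}\label{small}
\int_V\abs{\nabla^2\hat u_n}^2\to0,\qquad
\partial_\nu\hat u_n\to N\quad\mbox{in }L^2_{\rm loc}(\tM).
\end{equation}

The principal curvatures of $f_n$ are uniformly bounded. By
Lemma~\ref{dist}(c) of the appendix, $(V,G_n)$ contains a normal collar
$M\times[0,\delta]$ with $\delta$ independent of $n$. On the collar $G_n$ is
induced by $(x,t)\mapsto f_n(x)-tN_n(x)$, so it converges smoothly.
Integrating (\ref{small}) along the $t$-lines shows that $\hat u_n$ is bounded
in $W^{2,2}$ on compact subsets of $\tM\times[0,\delta]$. As $\hat u_n$ is
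harmonic with smoothly converging boundary values, elliptic estimates bound all
its derivatives on compact subsets of $\tM\times[0,\delta/2]$. So (\ref{small})
improves to
$$\varepsilon_n:=\max_M\abs{\nabla^2\hat u_n}\to0,\qquad
\partial_\nu\hat u_n\to N\quad\mbox{locally uniformly}.$$
In particular the singular values of $d\hat u_n$ tend to $1$ uniformly on $M$.

In flat coordinates the second derivatives of $\hat u_n$ are harmonic. Hence
$\abs{\nabla^2\hat u_n}^2$ is a subharmonic function on $V$, and
$\abs{\nabla^2\hat u_n}\le\varepsilon_n$ everywhere. By Lemma~\ref{dist}(a),
each point is joined to $M$ by a segment of length at most $1/\min H_n$. Along
this segment $d\hat u_n$ changes by at most $\varepsilon_n/\min H_n$ in a
parallel frame. Thus the singular values of $d\hat u_n$ tend to $1$ uniformly
on all of $V$, and $\hat u_n$ is an immersion for large $n$. The normal of
$\hat f_n$ points outward because $\partial_\nu\hat u_n\to N$.
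\end{pf}

\subsection{Conclusion and comments}

\begin{proposition}\label{clopen}
In the smooth topology, the solvable metrics form an open and closed subset of
$\{h:\Lambda(h)>0\}$.
\end{proposition}

\begin{pf}
Let $h_n\to h$ in this set, and choose ground states $\psi_n$. After passing to
a subsequence, they converge to a ground state $\psi$ of $h$. By
Lemma~\ref{period} their forms have primitives $F_n$ and $F$ on $\tM$. We
normalize them so that $F_n\to F$.

Suppose that $h$ is solvable. Then $\psi$ has no zeros and $F$ bounds. For
large $n$ the spinor $\psi_n$ has no zeros either. Lemma~\ref{transfer}, with
$f_n=F$ and $\hat f_n=F_n$, shows that $F_n$ bounds. So $h$ is not a limit of
unsolvable metrics.

Suppose instead that all $h_n$ are solvable. Then all $F_n$ bound, and $F$ is
an immersion with $H>0$ by Lemma~\ref{zeros}. Lemma~\ref{transfer}, with
$f_n=F_n$ and $\hat f_n=F$, shows that $F$ bounds. So $h$ is solvable.
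\end{pf}

Each conformal class is connected. Hence solvability depends only on the
conformal class.

\begin{pf}[Proof of Theorem~\ref{handle}]
We first prove existence.

In genus $0$, B\"ar's inequality $\lambda^2\,{\rm Area}\ge4\pi$ (\cite{baer92})
gives $\Lambda>0$ for all metrics. The space of metrics is convex, and the
round metric is solvable. So every metric is solvable.

In genus $1$, the quotients of a round solid cylinder by screw motions along
its axis realize every conformal torus with a marked meridian. A diffeomorphism
of the boundary which respects the meridian extends to the solid torus. So
again every metric is solvable.

In higher genus we use two published results. By Lawson and Michelsohn
\cite{lm}, attaching thin 1-handles to a ball gives an embedding of $V$ in
$\R^3$ with $H>0$. By Carlotto and Li \cite{cl}, the space $\mathcal R$ of
metrics with $\scal>0$ and $H>0$ on a compact connected orientable 3-manifold
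with boundary, if non-empty, has a path-connected quotient by the
diffeomorphism group.

A metric $G$ with $\scal\ge0$ and $H>0$ is conformal to one in $\mathcal R$.
Indeed, take $(1+\varepsilon v)^4G$, where $\Delta v=-1$, $v|_M=0$, and
$\varepsilon>0$ is small. So the admissible classes are exactly those induced
by $\mathcal R$. They all have $\Lambda>0$ by Proposition~\ref{bound}.

Consider the set of $G\in\mathcal R$ whose boundary metric is solvable. It is
invariant under diffeomorphisms, open and closed by Proposition~\ref{clopen},
and non-empty by \cite{lm}. Hence it is all of $\mathcal R$, and every metric
in an admissible class is solvable.

For uniqueness, let $G$ and $G'$ be two flat solutions for $h$. Both have
$\lambda=\Lambda(h)$. Apply Proposition~\ref{bound} to $G$ and to $G'$ with the
same ground state. After scaling, $G$ and $G'$ then have orientation preserving
developing maps which agree on $\tM$. So they induce the same $g$ and $A$ on
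$M$. By Lemma~\ref{unique} of the appendix, they are isometric by a map fixing
$M$ pointwise.
\end{pf}

\begin{remark}
Admissibility is a real restriction in higher genus. The Schwarz P surface
bounds a handlebody of genus $3$ in a flat 3-torus and has $H=0$. By
(\ref{gauss}), a parallel spinor restricts to a harmonic one on it. So
$\Lambda=0$, and this conformal class is not admissible for this handlebody.
\end{remark}

\begin{remark}
In positive genus the solution develops to an equivariant surface. It gives an
immersion of $M$ itself into $\R^3$ precisely when the holonomy of the unique
flat metric is trivial. We make no claim about half-densities which change
sign, nor about uniqueness among immersions which do not bound.
\end{remark}

\section{Spheres and scalar curvature}

\begin{pf}[Proof of Theorem~\ref{sphere}]
For the ball, $\Gamma$ is trivial and $\Lambda(h)=\lambda_1$. Flat metrics on
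the ball correspond to its immersions into $\R^3$ up to isometries of $\R^3$.
So part 2 is the genus $0$ case of Theorem~\ref{handle}, which does not use
\cite{cl}.

By the proof of Proposition~\ref{bound}, the $\lambda_1$-eigenspinors are, up
to the conformal factor in (\ref{conf}), the restrictions of the parallel
spinors of this flat ball. These form a quaternionic line, and the non-zero
ones vanish nowhere. This is part 1.
\end{pf}

\begin{corollary}
The Alexandrov embeddings $S^2\to\R^3$ with $H>0$, taken modulo similarities,
form a contractible space.
\end{corollary}

\begin{pf}
By Theorem~\ref{sphere}, the map $f\mapsto H^2g/\int H^2dA$ is a continuous
bijection from this space to the metrics of area one. Its inverse is
continuous, because ground states of converging metrics subconverge to a ground
state. The metrics of area one form a contractible space.
\end{pf}

\begin{pf}[Proof of Theorem~\ref{fill}]
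The conditions are necessary by Proposition~\ref{bound}. Conversely, let $G$ be
the flat metric of Theorem~\ref{handle}, so that $H^2g=\lambda^2h$ with
$\lambda=\Lambda(h)\ge1$. If $\lambda=1$ we are done. Otherwise solve the Robin
problem
$$\Delta v=-1\quad\mbox{in }V,\qquad
\partial_\nu v+\tfrac12(1-\lambda^{-1})Hv=0\quad\mbox{on }M .$$
The coefficient of $v$ is positive, so a solution exists, and it is positive by
the maximum principle. The metric $v^4G$ has scalar curvature $8v^{-5}>0$. Its
boundary has mean curvature
$$H'=v^{-2}\Big(H+\frac{2\,\partial_\nu v}{v}\Big)=\frac{H}{\lambda v^2}>0 .$$
Thus $H'^2\,v^4g=h$.
\end{pf}

\section*{Appendix: distance to a mean convex boundary}

Let $V$ be flat with $H>0$, and let $d$ be the distance to $M$. A shortest path
from a point $p$ to $M$ is a straight segment meeting $M$ orthogonally. We call
it a \emph{foot segment} of $p$. Part (a) below is classical, (b) is a form of
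Frankel's second variation argument, and (c) is a case of Howard's rolling
theorem \cite{howard}.

\begin{lemma}\label{dist}
(a) We have $d\le1/\min H$.\\
(b) Let $d(p)=T>0$, and let $B$ be a Euclidean ball about $p$ of small radius
$\varepsilon$. The initial pieces of all foot segments of $p$, with $p$
removed, lie in one component of $B\cap\{d<T\}$.\\
(c) Let $k$ be the maximum of the principal curvatures. For $\delta<1/k$, the
inward normal exponential map embeds $M\times[0,\delta]$.
\end{lemma}

\begin{pf}
(a) A foot segment does not extend beyond the first focal point. Along the
normal at $x\in M$, this point lies at distance at most $1/H(x)$.

(b) For a foot segment with unit direction $e$ at $p$, let $O_e$ be the open
ball of radius $\varepsilon/2$ about $p+\varepsilon e/2$. It contains the
initial piece of the segment, and it lies in $B\cap\{d<T\}$ by the triangle
inequality. Two such balls overlap unless their directions are opposite.

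In the opposite case the two segments form a chord of length $2T$, orthogonal
to $M$ at its ends $x$ and $y$. The parallel chord through $p+v$, for small
$v\perp e$, has length
$$2T-\tfrac12(A_x+A_y)(v,v)+o(\abs{v}^2).$$
Since $A_x+A_y$ has positive trace, this is less than $2T$ for suitable
arbitrarily small $v$. Such a chord lies in $\{d<T\}$ and joins $O_e$ to
$O_{-e}$ inside $B$.

(c) Let $c>0$ be the minimum of the cut distance on $M$. The normal exponential
map is then a diffeomorphism from $M\times[0,c)$ to $\{d<c\}$. Suppose $c<1/k$,
and let $p$ be a cut point with $d(p)=c$. It is not a focal point, so it has
finitely many feet $x_1,\dots,x_l$, with $l\ge2$. The preimage in
$M\times[0,c]$ of a small ball $B$ about $p$ lies in a union of disjoint
neighbourhoods of the points $(x_j,c)$. Hence the foot segments start into
different components of $B\cap\{d<c\}$. This contradicts (b).
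\end{pf}

\begin{lemma}\label{unique}
Let $G$ and $G'$ be flat metrics on $V$ inducing the same $g$ and $A$ on $M$,
with $H>0$. Then there is an isometry from $(V,G)$ to $(V,G')$ fixing $M$
pointwise.
\end{lemma}

\begin{pf}
Let $d$ and $d'$ be the two distance functions. For small $t$, normal
coordinates give an isometry $\sigma:\{d<t\}\to\{d'<t\}$ fixing $M$. These sets
are connected for every $t$, so such an isometry is unique when it exists. It
satisfies $d'\circ\sigma=d$. Let $T$ be the supremum of the $t$ for which it
exists. We must show that $T=\infty$, so suppose that $T$ is finite.

Let $d(p)=T$, and take $B$ and $O_e$ as in Lemma~\ref{dist}(b), with
$\varepsilon<T/2$. The image of the centre of $O_e$ has distance more than
$3\varepsilon/2$ from $M$. Hence $\sigma|_{O_e}$ extends, by the exponential
map, to a local isometry $\sigma_p$ on $B$. It agrees with $\sigma$ on the
whole component $C$ of $B\cap\{d<T\}$ given by Lemma~\ref{dist}(b).

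Every point of $\{d<T\}$ sufficiently close to $p$ belongs to $C$. Indeed, by
compactness its foot segment is close to a foot segment of $p$, and so runs
inside $B\cap\{d<T\}$ into one of the balls $O_{e'}$. Thus $\sigma_p=\sigma$ on
the part of $\{d<T\}$ in some ball of radius $r_p$ about $p$.

Each point of $\{d=T\}$ lies in the closure of $\{d<T\}$. Therefore the maps
$\sigma_p$, restricted to the balls of radius $r_p/3$, agree on overlaps. They
extend $\sigma$ to a local isometry on a neighbourhood of the compact set
$\{d\le T\}$, and hence on $\{d<T+\eta\}$ for some $\eta>0$.

For small $\eta$, the inverse $\sigma^{-1}$ extends in the same way to
$\{d'<T+\eta\}$. Neither extension increases the distance to $M$. So both
compositions are defined, and they are the identity by connectedness. This
contradicts the choice of $T$.
\end{pf}

\end{document}
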